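\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\cc}{\mathbf c}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Liouville first passage percolation: the geodesic has the holomorphic moments of a one-dimensional chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
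\maketitle

\begin{abstract}
Let $X\in\C$ be sampled from the length measure on the geodesic from $-1$ to $1$ in the $\gamma$-Liouville quantum gravity metric, the scaling limit of Liouville first passage percolation. For every $\gamma\in(0,2)$ we prove that $\E X^2=(\cc+2)/(3\cc)$, where $\cc=1+6Q^2$ and $Q=2/\gamma+\gamma/2$. More generally, for $n<Q^2/2$ the moment $\E X^n$ equals that of a point sampled from Gaussian multiplicative chaos on the straight segment. These identities follow from Virasoro constraints for the metric. The constraints also give a holomorphic factorization for the moments of the distance, and an explicit short-distance expansion of these moments in any bounded domain.
\end{abstract}

\section{Introduction}

This paper gives exact formulas for the scaling limit of Liouville first passage percolation (Liouville FPP). Let $h$ be the whole-plane Gaussian free field (GFF) with covariance
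\[
\E\, h(z)h(w)=-\log|z-w|+\log|z|_++\log|w|_+,\qquad |z|_+=\max(|z|,1).
\]
Fix $\gamma\in(0,2)$, let $d_\gamma$ be the dimension of $\gamma$-Liouville quantum gravity (LQG), and put
\[
\xi=\frac{\gamma}{d_\gamma},\qquad Q=\frac2\gamma+\frac\gamma2,\qquad \cc=1+6Q^2 .
\]
Liouville FPP gives a path $\pi$ the weight $\int_\pi e^{\xi h^*_\epsilon}|dz|$, where $h^*_\epsilon$ is the heat kernel mollification of $h$ at scale $\epsilon$. After a deterministic rescaling, the shortest path metric converges as $\epsilon\to0$ to the \emph{LQG metric} $D_h$ \cite{DDDF,GM}. Given $h$, sample a point $X$ from the normalized $D_h$-length measure on the geodesic from $-1$ to $1$.

We compare $X$ with a point on the straight segment. With $h_\epsilon$ denoting circle averages, let
\begin{equation}\label{eq:nu0}
\nu_0(dx)=\lim_{\epsilon\to0}\epsilon^{\gamma^2/4}e^{\gamma h_\epsilon(x)/\sqrt2}\,dx,\qquad x\in[-1,1].
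\end{equation}
This is the Gaussian multiplicative chaos with parameter $\gamma/2$ of the field $\sqrt2h$, whose covariance on the segment is $-2\log|x-y|$. Given $h$, sample $Y$ from $\nu_0$ normalized to have mass one.

\begin{theorem}\label{thm:main}
Let $\gamma\in(0,2)$. For every integer $0\le n<Q^2/2$ we have $\E|X|^n<\infty$ and
\[
\E X^n=\E Y^n .
\]
The common value is a rational function of $Q$. In particular,
\[
\E X^2=\frac{\cc+2}{3\cc}\quad\text{for all }\gamma\in(0,2),\qquad
\E X^4=\frac{3\cc^2+22\cc+56}{3\cc(5\cc+22)}\quad\text{for }\gamma<2\sqrt2-2 .
\]
\end{theorem}

For example, $\E X^2=14/39$ when $\gamma=\sqrt{8/3}$, the case of the Brownian map.

Theorem~\ref{thm:main} belongs to a three-parameter family. Take real numbers $\alpha_-,\alpha_+,s$, and set
\[
\sigma=s\xi,\qquad N=s/d_\gamma=\sigma/\gamma,\qquad q=Q-\alpha_--\alpha_+-\sigma .
\]
We assume throughout that
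\begin{equation}\label{eq:range}
\alpha_\pm<Q,\qquad|\alpha_+-\alpha_-|<Q,\qquad\sigma<4/\gamma,\qquad q>0 .
\end{equation}
When $\alpha_\pm=0$ this just says $\sigma<Q$. Define
\begin{align*}
\Phi&=h-\alpha_-\log|z+1|-\alpha_+\log|z-1|-\sigma\log|z|_+,\\
\nu(dx)&=(1+x)^{-\gamma\alpha_-/2}(1-x)^{-\gamma\alpha_+/2}\,\nu_0(dx).
\end{align*}
For a field $\Psi$ and an open set $U$, let $D_\Psi(U)$ be the infimum of the $D_\Psi$-lengths of paths in $U$ from $-1$ to $1$. Write $D=D_\Phi(\C)$. Let $\mu$ be the normalized length measure on the $D_\Phi$-geodesic from $-1$ to $1$, and let $|\nu|$ be the total mass of $\nu$. Let $B_R=\{|z|<R\}$.

\begin{theorem}\label{thm:general}
Assume \eqref{eq:range}.
\begin{enumerate}[(a)]
\item For every integer $0\le n<q^2/2$ we have $\E[D^s\int|z|^nd\mu]<\infty$ and
\begin{equation}\label{eq:moments}
\frac{\E\big[D^s\int z^n\,\mu(dz)\big]}{\E D^s}=\frac{\E\big[|\nu|^{N-1}\int x^n\,\nu(dx)\big]}{\E|\nu|^N}.
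\end{equation}
The right side is a rational function $M_n$ of $(Q,\alpha_-,\alpha_+,\sigma)$.
\item Let $\kappa<q^2/2$. As $R\to\infty$, uniformly over holomorphic $F$ on $B_R$ with $F(0)=0$ and $|F|\le1$,
\begin{equation}\label{eq:factor}
\frac{\E\, D_{\Phi+\Re F}(B_R)^s}{\E D^s}=\left|\frac{\E\big(\int e^{\gamma F/2}d\nu\big)^N}{\E|\nu|^N}\right|^2+O(R^{-\kappa}).
\end{equation}
\end{enumerate}
\end{theorem}

The integral in \eqref{eq:factor} has positive real part, and the power is the principal one. For any fixed $\gamma$, the number $q$ can be made arbitrarily large by taking $s$, or $\alpha_-=\alpha_+$, very negative. For $\alpha_\pm=0$ we will find
\begin{equation}\label{eq:M2}
M_2=\frac{(2Q-\sigma)^2+2}{2(2Q-\sigma)(3Q-\sigma)+2}.
\end{equation}

The next result concerns the field with Dirichlet boundary conditions. Its case $s=1$ is the continuum counterpart of the expected distance studied by Ding and Goswami \cite{DG16}.

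\begin{theorem}\label{thm:domain}
Let $h^U$ be the zero-boundary GFF on a bounded domain $U$, with covariance $-\log|z-w|+g(z,w)$, and let $z_0\in U$. Take $\alpha_\pm=0$, $\sigma=s\xi<Q$ and $\kappa<q^2/2$, where $q=Q-\sigma$. As $u\to0$ in $\C$,
\[
\E\, D_{h^U}(z_0-u,z_0+u)^s=(\E D^s)\,|u|^{\sigma Q-\sigma^2/2}\,e^{\sigma^2g(z_0,z_0)/2}\Big(1+\sum_{2\le j<q^2/2}T_j(u)+O(|u|^\kappa)\Big).
\]
Here $T_j$ is the homogeneous polynomial of degree $j$ in $(u,\bar u)$ given by \eqref{eq:Tj}. Its coefficients are polynomial in the derivatives of $g$ at $(z_0,z_0)$ and rational in $(Q,\sigma)$. For instance,
\[
T_2(u)=\Re\Big[u^2\Big(\sigma^2M_2\,\partial_z^2g+\frac{2\sigma(1-M_2)}{2Q-\sigma}\big(\partial_z\partial_wg+\sigma^2(\partial_zg)^2\big)\Big)\Big].
\]
\end{theorem}

At high temperature, therefore, the number $d_\gamma$ and one normalizing constant determine the expected distance up to a relative error of order about $|u|^{2/\gamma^2}$. We also obtain an explicit inequality between $d_\gamma$ and the transversal fluctuation of the geodesic.

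\begin{corollary}\label{cor:wander}
For every $\gamma\in(0,2)$, the point $X$ of Theorem~\ref{thm:main} satisfies
\[
\cc\,\E(\Im X)^2\ \ge\ 2Q^2\Big(\frac{d_\gamma}{2+\gamma^2/2}-1\Big)-1 .
\]
\end{corollary}

With the bound $d_\gamma\ge2+c\gamma^{4/3}/\log(1/\gamma)$ from \cite{DG19,DGw}, this gives $\E(\Im X)^2\ge c'\gamma^{4/3}/\log(1/\gamma)$ for small $\gamma$.

\begin{remark}\label{rem:selberg}
If $N$ is a positive integer, $M_n$ is the average of $x_1^n$ under the Selberg density proportional to
\[
\prod_{i=1}^N(1+x_i)^{-\gamma\alpha_-/2}(1-x_i)^{-\gamma\alpha_+/2}\prod_{i<j}|x_i-x_j|^{-\gamma^2/2}\quad\text{on }[-1,1]^N .
\]
For $s=d_\gamma$ and $\alpha_\pm=0$, the moments in \eqref{eq:moments} are thus those of the uniform law on $[-1,1]$. In the language of conformal field theory, $\Phi$ biased by $D^s$ is, modulo additive constants, the Liouville field of \cite{DKRV} with insertions $(\alpha_-,\alpha_+,Q+q)$ at $(-1,1,\infty)$, conditioned on the distance instead of the area. Theorem~\ref{thm:general} says that $D^{d_\gamma}$ plays the role of one screening charge of \cite{DF}.
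\end{remark}

\begin{remark}
These results do not determine $d_\gamma$, because the formulas involve $s$ and $\xi$ only through $s\xi$. They concern the continuum metric, and we make no claim for lattice weights. We also do not claim that the threshold $q^2/2$ is optimal.
\end{remark}

\subsection{Background and related work}

Ding and Goswami \cite{DG16} showed that the weight exponent of Liouville FPP is below $1$ at high temperature, and they sharpened the bound in \cite{DG19}. The exponent was later identified as $\xi Q$ \cite{DZZ,DGw}. The limiting metric was constructed in \cite{DDDF,DFGPS,GM}, and its conformal covariance was proved in \cite{GMcov}. The only known value of the dimension is $d_{\sqrt{8/3}}=4$; see \cite{GP,CC} for bounds.

Much is known qualitatively about the geodesics. They coalesce \cite{GMconf}, they are not SLE curves \cite{MQ}, and their Euclidean dimension exceeds $1$ \cite{FG}. See \cite{BBG,BK} for their local structure. For $\gamma=\sqrt{8/3}$, the identification with the Brownian map \cite{MS} gives exact laws for intrinsic quantities, such as those in \cite{BG}, but these laws do not locate a geodesic in the plane. We are not aware of an earlier exact formula for the position of an LQG geodesic at any $\gamma$, apart from consequences of M\"obius symmetry.

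The situation for the LQG \emph{measure} is very different. Kupiainen, Rhodes and Vargas proved Ward identities with central charge $\cc$ \cite{KRV1} and the DOZZ formula \cite{KRV2}. Remy and Zhu found the law of $|\nu|$ \cite{RZ}. Fyodorov and Le Doussal \cite{FLD} computed the moments of the Selberg density as sums over partitions, and continued them to $N=0$ by the replica method. So the rational functions $M_n$ are not new. What is new is that they describe geodesics. As a check, at $\cc=25$ our formulas give $17/50$ and $311/1470$ for the second and fourth moments of $(1+Y)/2$, the two numbers in \cite[Prediction~3]{FLD}.

Several ideas in the proof come from elsewhere. Virasoro integration by parts was used to determine moments of conformal restriction measures on loops in \cite{CP,BJ}; see also \cite{GQW}. Lemma~\ref{lem:unique} is a form of a classical fact about Fock modules, and the operator in its proof is of Calogero--Sutherland type, written in terms of Virasoro generators as in \cite{AMOS}. The first variation of an LQG distance is studied in \cite{Cai}.

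\subsection{New challenges for the metric compared with the measure}

Ward identities for the measure are proved by Gaussian integration by parts against the integrand $e^{\gamma h}$. The distance is an infimum over paths and has no such integrand. Its logarithm is only Lipschitz in the field. Its second variation includes a contribution from ties between competing paths, about which we have no explicit information. We therefore put all higher derivatives on the Gaussian density. They enter as unknowns in a linear system, which turns out to have a unique solution.

A second difficulty is that the system closes only if we use polynomial vector fields and polynomial shifts of the field. The former do not generate conformal maps of the plane, and the latter are unbounded. We have to work in $B_R$, where an identity of degree $n$ magnifies boundary errors by $R^n$. These errors are of order about $R^{-Q^2/2}$ in the setting of Theorem~\ref{thm:main}. For $n=2$ and $\gamma$ near $2$, we cannot afford to lose any fixed power of $R$. This is why we work in $L^\theta$ with $\theta$ close to $1$.

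\subsection{A heuristic outline of the proof}

We sketch the computation of $\E X^2$, ignoring the behavior at infinity. Let $H=\xi^{-1}\log D_h(-1,1)$, and write $\partial_fH$ for its derivative in the direction $f$, extended complex-linearly. Then $\partial_fH=\int f\,d\mu$. Put $a=\E\,\partial_{z^2}H=\E X^2$ and $b=\E\,\partial_z\partial_zH$, where the subscripts are the functions $z^2$ and $z$.

Let $v$ be a polynomial vanishing at $\pm1$. Changing coordinates by $z\mapsto z+tv(z)$ does not change $H$. To first order, it changes the mean of the field by $\Re(tQv')$ and the covariance by $-\Re\big(t\frac{v(z)-v(w)}{z-w}\big)$. A change of covariance acts on expectations through second derivatives. Taking $v=z^3-z$ gives
\[
Q(3a-1)-b/2=0 .
\]
Next take $v=z^2-1$, add a small linear function to $h$, and differentiate in its slope. This gives
\[
Qb+a-1=0 .
\]
Eliminating $b$, we get $a=(2Q^2+1)/(6Q^2+1)$.

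Section~\ref{sec:prelim} contains the estimates needed to justify this. Section~\ref{sec:virasoro} solves the full system of identities and checks that the chaos satisfies it. Section~\ref{sec:multi} proves it for the metric.

\subsection{Notation convention}

Let $n_*$ be the largest integer strictly below $q^2/2$, and fix $\kappa\in(n_*,q^2/2)$. It suffices to prove the theorems for such $\kappa$. Note that $\kappa<n_*+1$. Put $q_0=q+\sigma=Q-\alpha_--\alpha_+$. Until Subsection~\ref{subsec:proofs}, the letters $r,R$ denote powers of $2$ that are at least $64$. Constants $C$ may depend on $\gamma,\alpha_\pm,s,\kappa$, but not on $r,R$. We abbreviate $h_r(0)$ to $h_r$ and $\int f\,d\mu$ to $\mu(f)$. A functional $\cG$ of a field is called \emph{homogeneous} if $\cG(\Psi+a)=e^{\sigma a}\cG(\Psi)$ for all real constants $a$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Some results on the LQG metric and on chaos}

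We use the following known facts. In (F1)--(F3), $\Psi$ is a GFF plus a continuous function on an open set.
\begin{enumerate}[(F1)]
\item $D_\Psi$ is a length metric inducing the Euclidean topology. The lengths of paths in an open set $U$ are determined by $\Psi|_U$ \cite{GM,GMcov}.
\item Almost surely, for every continuous $f$, the length element of $D_{\Psi+f}$ is $e^{\xi f}$ times that of $D_\Psi$ \cite{DFGPS,GM}.
\item Let $\phi$ be a deterministic conformal map. Almost surely, for every path $\pi$, the $D_\Psi$-length of $\phi\circ\pi$ equals the $D_{\Psi\circ\phi+Q\log|\phi'|}$-length of $\pi$ \cite{GMcov}.
\item The $D_h$-distance between two disjoint circles has finite moments of all real orders \cite[Theorem~1.9]{DFGPS}. For $h^\alpha=h-\alpha_-\log|z+1|-\alpha_+\log|z-1|$ with $\alpha_\pm<Q$, we have $\E D_{h^\alpha}(B_{16})^a<\infty$ whenever $a\xi<2(Q-\max\alpha_\pm)$ \cite[Theorem~1.11]{DFGPS}.
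\item $\E|\nu|^a<\infty$ whenever $a\gamma<\min\{4/\gamma,\,2(Q-\max\alpha_\pm)\}$ \cite{RZ}. Suppose $\phi$ is conformal near $[-1,1]$ and restricts to an increasing bijection of this segment. Then the pullback of $\nu_0$ by $\phi$ is the measure \eqref{eq:nu0} for the field $h\circ\phi+2^{-1/2}Q\log|\phi'|$. This is the coordinate change rule for quantum boundary length \cite[Section~6]{DS}.
\end{enumerate}
For fields with logarithmic singularities at $\pm1$, lengths are measured away from these two points, and (F1)--(F3) are applied in their complement. The assumptions \eqref{eq:range} give
\begin{equation}\label{eq:room}
\sigma<q_0<2(Q-\max\alpha_\pm).
\end{equation}
In particular, $D^s$ and $|\nu|^N$ have finite moments of some order greater than $1$.

\subsection{Some estimates on long excursions}

At scale $R$ we use the field
\[
\Phi^R=h^\alpha-h_{8R}-\tfrac\sigma2\log(8R).
\]
Its covariance on $B_{8R}$ is $\log\frac{8R}{|z-w|}$. The variable $h_{8R}$ has variance $\log(8R)$, and its covariance with $h(z)$ is $\log|z|_+$ for $|z|\le8R$. So Girsanov's theorem gives
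\begin{equation}\label{eq:girsanov}
\E\,\cG(\Phi^R)=\E\big[e^{-\sigma h_{8R}-\frac{\sigma^2}2\log(8R)}\cG(h^\alpha)\big]=\E\,\cG(\Phi)
\end{equation}
for every nonnegative or integrable homogeneous functional $\cG$ of the field on $B_R$.

For a given field, let $D^+$ be the distance from $-1$ to $1$ inside $B_{16}$. Let $D^-$ be the distance between the circles of radii $1/2$ and $1$ centered at $1$, and let $A_R$ be the distance between $\partial B_{R/4}$ and $\partial B_{R/2}$. All our boundary errors will be controlled by
\[
\cE_R=\big((D^+)^{q_0/\xi}+(D^-)^{q_0/\xi}\big)A_R^{-q/\xi}.
\]
This is a homogeneous functional of the field on $B_R$. Since $y^s=y^{q_0/\xi}y^{-q/\xi}$ and $q>0$,
\begin{equation}\label{eq:y}
y^s\le C\cE_R\quad\text{whenever}\quad e^{-\xi}\max(A_R,D^-)\le y\le e^\xi D^+ .
\end{equation}

\begin{lemma}\label{lem:stable}
Let $U\supset\overline{B_{R/2}}$ be open, and let $f$ be continuous on $U$ with $|f|\le1$ on $\overline{B_{R/2}}$. Then
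\[
\big|D_{\Psi+f}(U)^s-D_{\Psi+f}(B_{R/2})^s\big|\le C\cE_R(\Psi).
\]
\end{lemma}
\begin{proof}
By (F2), both distances lie between $e^{-\xi}D^-$ and $e^\xi D^+$. Suppose they differ. Then all nearly optimal paths for the smaller one, $D_{\Psi+f}(U)$, leave $B_{R/2}$. So both distances are at least $e^{-\xi}A_R$, and \eqref{eq:y} applies to each.
\end{proof}

\begin{lemma}\label{lem:tail}
For $\theta>1$ sufficiently close to $1$, we have $\|\cE_R(\Phi^R)\|_{L^\theta}\le CR^{-\kappa}$. The choices of $\theta$ and $C$ can be made locally uniformly in $\sigma$.
\end{lemma}
\begin{proof}
Let $W$ be the value of $(D^+)^{q_0/\xi}+(D^-)^{q_0/\xi}$ for the field $h^\alpha$. By (F4) and \eqref{eq:room}, $W$ has a finite moment of some order greater than $1$. Let $\tilde A=(8R)^{-\xi Q}A_R(h-h_{8R})$. By (F3) and the scale invariance of the GFF, $\tilde A$ has the law of $D_h(\partial B_{1/32},\partial B_{1/16})$. By (F2),
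\[
\cE_R(\Phi^R)\le CR^{-\sigma^2/2-qq_0}\,e^{-q_0h_{8R}}\,W\tilde A^{-q/\xi}.
\]
Raise this to the power $\theta$, and remove $e^{-\theta q_0h_{8R}}$ by Girsanov's theorem. This produces the factor $(8R)^{\theta^2q_0^2/2}$ and shifts $h$ by $-\theta q_0\log|z|_+$ on $\overline{B_{8R}}$. The shift of $h$ on $B_{16}$ is bounded uniformly in $R$, and so is the shift of $h-h_{8R}$ on $\overline{B_{R/2}}\setminus B_{R/4}$. Hence $W$ and $\tilde A$ change by bounded factors. For $\theta$ near $1$, H\"older's inequality and (F4) give $\|W\tilde A^{-q/\xi}\|_{L^\theta}\le C$. Therefore
\[
\|\cE_R(\Phi^R)\|_{L^\theta}\le CR^{-\sigma^2/2-qq_0+\theta q_0^2/2}=CR^{-q^2/2+(\theta-1)q_0^2/2}.
\]
The exponent is at most $-\kappa$ for $\theta$ near $1$. The uniformity holds because $W$, $\tilde A$ and $q_0$ do not depend on $\sigma$.
\end{proof}

From now on we fix such a $\theta$, small enough that $D_{\Phi^R}(B_R)^s\in L^\theta$. This is possible by (F4) and \eqref{eq:room}.

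For the field $\Phi$, define the event
\[
\Omega_R=\{D<A_R\}=\{D_\Phi(B_R)<A_R\}.
\]
On $\Omega_R$, nearly optimal paths stay in $B_{R/2}$ and $D=D_\Phi(B_R)$. On $\Omega_R^c$, the bound \eqref{eq:y} applies to both $D$ and $D_\Phi(B_R)$. So \eqref{eq:girsanov} and Lemma~\ref{lem:tail} give
\begin{equation}\label{eq:bad}
\E\big[D^s+D_\Phi(B_R)^s;\,\Omega_R^c\big]\le CR^{-\kappa}.
\end{equation}
These bounds are summable, so almost surely $\Omega_R$ holds for all large $R$. A geodesic then exists by the Arzel\`a--Ascoli theorem.

\begin{lemma}\label{lem:geodesic}
The measure $\mu$ is almost surely the same for all geodesics from $-1$ to $1$. Moreover, let $f$ be a smooth real function with $|f(z)|\le1+|z|^n$, where $n\le n_*$. Then:
\begin{enumerate}[(i)]
\item $\E[D^s\mu(|f|);\,\Omega_R^c]\le CR^{n-\kappa}$. In particular, $\E[D^s\mu(|f|)]<\infty$.
\item $\displaystyle\lim_{R\to\infty}\frac d{d\tau}\Big|_{\tau=0}\E\,D_{\Phi+\tau f}(B_R)^s=\sigma\,\E[D^s\mu(f)]$.
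\item For fixed $\alpha_\pm$, the quantity $\E[D^s\mu(f)]$ is continuous in $\sigma$ as long as \eqref{eq:range} holds and $n<q^2/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For any smooth $f$, the function $\psi(\tau)=\log D_{\Phi+\tau f}(B_R)$ is Lipschitz with constant $\xi\sup_{B_R}|f|$. So it is differentiable at almost every $\tau$. Modulo additive constants, the laws of $(\Phi+\tau f)|_{B_R}$ are mutually absolutely continuous. By Fubini's theorem, $\psi$ is therefore almost surely differentiable at $0$.

On $\Omega_R$, any geodesic is a competitor for the perturbed distance. Hence $\psi(\tau)\le\psi(0)+\log\mu(e^{\xi\tau f})$ for $\tau$ of either sign, which forces
\begin{equation}\label{eq:first}
\psi'(0)=\xi\mu(f)\quad\text{on }\Omega_R .
\end{equation}
Using a countable dense family of test functions, we conclude that $\mu$ is unique.

On $\Omega_R^c$, let $r\ge R$ be the largest scale at which $\Omega_r$ fails. Then $\mu$ is supported in $B_r$. So \eqref{eq:bad} bounds the expectation in (i) by $C\sum_{r\ge R}r^{n-\kappa}\le CR^{n-\kappa}$.

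By dominated convergence, the derivative in (ii) is $s\,\E[D_\Phi(B_R)^s\psi'(0)]$. The event $\Omega_R^c$ contributes $O(R^{n-\kappa})$, by \eqref{eq:bad}. Now (ii) follows from \eqref{eq:first} and (i).

For (iii), note that $D^s\mu(f)\mathbf 1_{\Omega_R}$ is a homogeneous functional of the field on $B_R$. By \eqref{eq:girsanov}, we may compute its expectation with $\Phi^R$, which depends on $\sigma$ only through an additive constant. So this expectation is continuous in $\sigma$, by dominated convergence. The bound in (i) is locally uniform in $\sigma$, and (iii) follows.
\end{proof}

\subsection{Harmonic perturbations of the free field}

A \emph{perturbation at scale $R$} is a pair $\omega=(m,K)$ of bounded complex-valued functions. Here $m$ is harmonic on $B_{3R}$, and $K$ is symmetric on $B_{3R}\times B_{3R}$ and harmonic in each variable. We put $\|\omega\|_R=\sup|m|+\sup|K|$, with the suprema taken over these sets. We call $\omega$ \emph{real} if $m$ and $K$ are real-valued.

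\begin{lemma}\label{lem:gauss}
For each $\theta>1$ there is $\delta>0$, independent of $R$, with the following property. Let $\cG$ be a functional of the field on $B_R$ with $\cG(\Phi^R)\in L^\theta$. Then there is a holomorphic function $\omega\mapsto\E^R_\omega\cG$ on $\{\|\omega\|_R<\delta\}$, linear in $\cG$, such that:
\begin{enumerate}[(i)]
\item For real $\omega$, it is the expectation of $\cG$ for the Gaussian field whose mean and covariance are those of $\Phi^R$ plus $m$ and $K$, respectively.
\item $|\E^R_\omega\cG|\le2\|\cG(\Phi^R)\|_{L^\theta}$.
\item Its derivative in the direction $(0,f_1\otimes f_2+f_2\otimes f_1)$ equals its mixed second derivative in the directions $(f_1,0)$ and $(f_2,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(e_a)$ list the constant function $\sqrt{\log4}$ and the functions $k^{-1/2}\Re(z/2R)^k$ and $k^{-1/2}\Im(z/2R)^k$ for $k\ge1$. With $G$ the Green's function of $B_{2R}$,
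\[
\log\frac{8R}{|z-w|}=G(z,w)+\sum_ae_a(z)e_a(w),\qquad z,w\in B_{2R}.
\]
So on $B_{2R}$, the field $\Phi^R$ is the sum of its mean, a zero-boundary GFF, and an independent series $\sum_a\zeta_ae_a$ with i.i.d.\ standard Gaussian coefficients.

Expand $m=\sum m_ae_a$ and $K=\sum K_{ab}\,e_a\otimes e_b$, and identify $m$ and $K$ with their arrays of coefficients. Put $\lambda_a=(3/4)^{\deg e_a}$. Computing Fourier coefficients on circles of radius close to $3R$ gives
\[
|m_a|\le C\delta\lambda_a,\qquad|K_{ab}|\le C\delta\lambda_a\lambda_b .
\]
For small $\delta$, the Neumann series shows that the entries of $L=I-(I+K)^{-1}$ obey a bound of the same form as those of $K$. Define
\[
\rho_\omega=\det(I+K)^{-1/2}\exp\Big(\tfrac12(\zeta-m)^{T}L(\zeta-m)+m^T\zeta-\tfrac12m^Tm\Big).
\]
For real $\omega$, this is the density of $N(m,I+K)$ with respect to $N(0,I)$. It is holomorphic in $\omega$, and $|\rho_\omega|\le\exp(C\delta(1+S^2))$ with $S=\sum_a\lambda_a|\zeta_a|$. Since $S$ has Gaussian tails, this bound has $L^{\theta/(\theta-1)}$ norm at most $2$ when $\delta$ is small. Thus $\E^R_\omega\cG=\E[\rho_\omega\cG(\Phi^R)]$ is holomorphic and satisfies (i) and (ii). For real $\omega,f_1,f_2$, part (iii) is the heat equation for Gaussian densities. It extends to the complex case by bilinearity and analytic continuation.
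\end{proof}

The last lemma of this section lets us differentiate an approximate identity with almost no loss.

\begin{lemma}\label{lem:interp}
Let $A$ be holomorphic on the unit polydisc of $\C^\ell$. Suppose $|A|\le1$ everywhere and $|A|\le\eta\le1$ at real points. Then for each multi-index $\beta$ and each $\epsilon>0$, we have $|\partial^\beta A(0)|\le C_{\ell,\beta,\epsilon}\,\eta^{1-\epsilon}$.
\end{lemma}
\begin{proof}
For $\rho\le1/2$, the Taylor polynomial of $A$ of degree $k\ge|\beta|$ is bounded by $\eta+C_k\rho^{k+1}$ on $[-\rho,\rho]^\ell$. By scaling and the equivalence of norms on polynomials of degree at most $k$,
\[
|\partial^\beta A(0)|\le C_k\,\rho^{-|\beta|}(\eta+\rho^{k+1}).
\]
Take $\rho=\frac12\eta^{1/(k+1)}$ with $k$ large.
\end{proof}

\section{Virasoro constraints and the chaos on a segment}\label{sec:virasoro}

\subsection{The constraints and their solution}

We first record the effect of a polynomial change of coordinates. For $n\ge1$, let
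\[
v(z)=z^{n+1}-z^{n-1},\qquad\phi_t(z)=z+tv(z),\qquad V(z,w)=\frac{v(z)-v(w)}{z-w}.
\]
The map $\phi_t$ fixes $\pm1$. Let $f=\sum_{k\ge1}(t_kz^k+\bar t_k\bar z^k)$ be a finite sum. For small $t\in\C$, the mean and covariance of $(\Phi^R+f)\circ\phi_t+Q\log|\phi_t'|$ are those of $\Phi^R$ plus $m_t$ and $K_t$, where
\begin{equation}\label{eq:mK}
K_t=-\log|1+tV|,\qquad m_t=f\circ\phi_t+Q\log|\phi_t'|+\alpha_-K_t(\cdot,-1)+\alpha_+K_t(\cdot,1).
\end{equation}
Let a dot denote twice the Wirtinger derivative $\partial/\partial t$ at $t=0$. With sums over $i,j\ge0$,
\begin{equation}\label{eq:dots}
\begin{split}
\dot K&=-V=-\sum_{i+j=n}z^iw^j+\sum_{i+j=n-2}z^iw^j,\\
\dot m&=(nQ+q_0)z^n+(\alpha_--\alpha_+)z^{n-1}-(n-1)Qz^{n-2}+2\sum_{k\ge1}kt_k\big(z^{n+k}-z^{n+k-2}\big).
\end{split}
\end{equation}

Introduce variables $p_1,p_2,\dots$, give $p_k$ \emph{weight} $k$, and set $p_0=\sigma$. The weight $|P|$ of a polynomial is the largest weight of its monomials. In the applications, $p_k$ will stand for differentiation in the direction $z^k$. Motivated by \eqref{eq:dots}, define
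\begin{equation}\label{eq:Ln}
\begin{split}
\cL_nP={}&\Big[(nQ+q_0)p_n+(\alpha_--\alpha_+)p_{n-1}-(n-1)Qp_{n-2}-\tfrac12\sum_{i+j=n}p_ip_j+\tfrac12\sum_{i+j=n-2}p_ip_j\Big]P\\
&+2\sum_{k\ge1}k\,(p_{n+k}-p_{n+k-2})\frac{\partial P}{\partial p_k}.
\end{split}
\end{equation}
Thus $|\cL_nP|\le n+|P|$. The last sum in \eqref{eq:Ln} corresponds to the last sum in \eqref{eq:dots} through the Leibniz rule
\begin{equation}\label{eq:leibniz}
P(\partial)\big(t_k\,\mathcal Y\big)(0)=\frac{\partial P}{\partial p_k}(\partial)\,\mathcal Y(0).
\end{equation}
Here $\mathcal Y$ is any smooth function of the $t_k$, and $P(\partial)$ is obtained by replacing $p_k$ with $\partial/\partial t_k$.

\begin{lemma}\label{lem:unique}
There is a linear functional $\Lambda$ on $\C[p_1,p_2,\dots]$, whose values on monomials are real rational functions of $(Q,\alpha_\pm,\sigma)$ with no poles in the range \eqref{eq:range}, with the following property. Let $k\ge0$, and let $\ell$ be a linear functional on polynomials of weight at most $k$ such that $\ell(\cL_nP)=0$ whenever $n+|P|\le k$. Then $\ell=\ell(1)\Lambda$ on these polynomials.
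\end{lemma}
\begin{proof}
Let $\cH P=\sum_{n\ge1}n\,\cL_n(\partial P/\partial p_n)$. This operator kills constants and does not increase weight, and $\ell(\cH P)=0$ for $|P|\le k$. The part of $\cH$ that preserves weight is
\[
\cH_0=\sum_{n\ge1}n(nQ+q)\,p_n\frac\partial{\partial p_n}+2\sum_{i,j\ge1}ij\,p_{i+j}\frac{\partial^2}{\partial p_i\partial p_j}-\frac12\sum_{i,j\ge1}(i+j)\,p_ip_j\frac\partial{\partial p_{i+j}} .
\]
Use the inner product in which the monomials are orthogonal and $\prod_ip_i^{a_i}$ has squared norm $\prod_i(4i)^{a_i}a_i!$. The adjoint of multiplication by $p_i$ is then $4i\,\partial/\partial p_i$. So the last two terms of $\cH_0$ have the form $J-J^*$. The first term is diagonal, and it is positive on nonconstant monomials. Therefore $\Re(P,\cH_0P)>0$ for every nonzero $P$ of a fixed positive weight, and $\cH_0$ is invertible in each positive weight.

By induction on the weight, every $P$ can now be written uniquely as $P=\Lambda(P)+\cH P'$, where $\Lambda(P)$ is a constant and $P'$ has no constant term. Moreover $|P'|\le|P|$. Cramer's rule gives the claimed rationality. Applying $\ell$ finishes the proof.
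\end{proof}

\subsection{The chaos satisfies the constraints}

For small finitely supported $\mathbf t=(t_1,t_2,\dots)$, define
\[
\cM(\mathbf t)=\E\Big(\int e^{\gamma\sum_kt_kx^k}\nu(dx)\Big)^N\Big/\,\E|\nu|^N .
\]

\begin{lemma}\label{lem:chaos}
For all $P$ and $n$, we have $P(\partial)\cM(0)=\Lambda(P)$ and $\Lambda(\cL_nP)=0$. In particular, the right side $M_n$ of \eqref{eq:moments} satisfies $\Lambda(p_n)=\sigma M_n$.
\end{lemma}
\begin{proof}
Take $t$ and the $t_k$ to be small and real. Regard $|\nu|^N$ as a functional of the field $\chi=\sqrt2h$ on the segment. Adding $f=2\sum t_kx^k$ to $\chi$ turns its expectation into $\E|\nu|^N\cdot\cM(\mathbf t)$. So differentiation in the direction $x^k$ acts on $\cM$ as $\frac12\partial_k$, where $\partial_k=\partial/\partial t_k$ for $k\ge1$ and $\partial_0=\gamma N=\sigma$.

By (F5), the functional takes the same value on $\chi+f$ as on $\chi\circ\phi_t+m_t$. The latter field has mean $m_t$ and covariance $-2\log|x-y|+2K_t(x,y)$. So the expectation for this field does not depend on $t$.

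We can differentiate this expectation using Lemma~\ref{lem:gauss} at the fixed scale $R=64$, with an exponent close enough to $1$ for (F5) to apply. Indeed, on the unit disk $\Phi^R$ differs from $h$ by a deterministic function and an independent Gaussian constant, and the constant only multiplies expectations by a fixed factor. On the segment, the derivatives of $m_t$ and $K_t$ in real $t$ are $\dot m$ and $\dot K$.

Thus each monomial $x^k$ of $\dot m$ contributes $\frac12\partial_k$. By Lemma~\ref{lem:gauss}(iii), each monomial $x^iy^j$ of $\dot K$ contributes $2\cdot\frac12\cdot\frac14\partial_i\partial_j$. The sum of these terms annihilates $\cM$. Multiply by $2$, apply $P(\partial)$ at $\mathbf t=0$, and use \eqref{eq:leibniz}. The result is $(\cL_nP)(\partial)\cM(0)=0$. Since $\cM(0)=1$, Lemma~\ref{lem:unique} gives both claims. Finally, $\partial_n\cM(0)=\gamma NM_n=\sigma M_n$.
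\end{proof}

By dominated convergence, $M_n$ is continuous in $\sigma$. So $M_n$ is the rational function $\Lambda(p_n)/\sigma$, also at $\sigma=0$.

\subsection{Explicit values in low weight}\label{subsec:low}

Let $\alpha_\pm=0$. The relation $\Lambda(\cL_11)=0$ gives $\Lambda(p_1)=0$. The relations for $\cL_1p_1$ and $\cL_21$ read
\[
(2Q-\sigma)\Lambda(p_1^2)+2\Lambda(p_2)-2\sigma=0,\qquad(3Q-\sigma)\Lambda(p_2)-\tfrac12\Lambda(p_1^2)-Q\sigma+\tfrac12\sigma^2=0 .
\]
They yield \eqref{eq:M2} and
\begin{equation}\label{eq:p11}
\Lambda(p_1^2)=\frac{2\sigma(1-M_2)}{2Q-\sigma}.
\end{equation}
At $\sigma=0$ we get $M_2=(\cc+2)/(3\cc)$.

For weight four, write $[ij\cdots]=\lim_{\sigma\to0}\Lambda(p_ip_j\cdots)/\sigma$. These limits exist because $\cM\equiv1$ when $\sigma=0$. The relations for $\cL_1p_3$, $\cL_1(p_2p_1)$, $\cL_1p_1^3$, $\cL_2p_2$ and $\cL_2p_1^2$ become
\begin{gather*}
Q[31]+3([4]-[2])=0,\qquad Q[211]+2([31]-[11])+[22]=0,\qquad Q[1111]+3[211]=0,\\
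3Q[22]-\tfrac12[211]+4([4]-[2])=0,\qquad3Q[211]-\tfrac12[1111]+4([31]-[11])=0 .
\end{gather*}
Solving gives $[211]=16Q[11]/(5\cc+22)$ and $[4]-[2]=-(\cc+6)[211]/16$. By \eqref{eq:p11}, $Q[11]=2(\cc-1)/(3\cc)$. Hence
\[
M_4=[4]=\frac{\cc+2}{3\cc}-\frac{2(\cc-1)(\cc+6)}{3\cc(5\cc+22)}=\frac{3\cc^2+22\cc+56}{3\cc(5\cc+22)} .
\]

\section{Multi-scale analysis of the distance}\label{sec:multi}

We now show that the distance satisfies the same constraints. Subsection~\ref{subsec:conv} constructs its derivatives in polynomial directions as limits over scales. Subsection~\ref{subsec:ward} identifies them, and Subsection~\ref{subsec:rem} bounds the Taylor remainder. The main results are deduced in Subsection~\ref{subsec:proofs}.

\subsection{Convergence across scales}\label{subsec:conv}

For $\|\omega\|_R<\delta$, define
\[
\cZ_R(\omega)=\E^R_\omega\big[D_\bullet(B_R)^s\big],
\]
where the bullet marks the field. By \eqref{eq:girsanov},
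\begin{equation}\label{eq:Zreal}
\cZ_R(m,0)=\E\,D_{\Phi+m}(B_R)^s\quad\text{for real }m .
\end{equation}
Put $\Delta_{64}=\cZ_{64}$, and $\Delta_r=\cZ_r-\cZ_{r/2}$ for $r\ge128$.

\begin{lemma}\label{lem:incr}
If $\|\omega\|_r<\delta$, then $|\Delta_r(\omega)|\le Cr^{-\kappa}$. Consequently $|\cZ_R(\omega)|\le C$ whenever $\|\omega\|_R<\delta$.
\end{lemma}
\begin{proof}
The case $r=64$ is Lemma~\ref{lem:gauss}(ii). Let $r\ge128$. For real $\omega$, the field defining $\E^r_\omega$ is obtained in law from the one defining $\E^{r/2}_\omega$ by adding an independent Gaussian constant $a$, with mean $-\frac\sigma2\log2$ and variance $\log2$. Since $\E e^{\sigma a}=1$, we have $\cZ_{r/2}(\omega)=\E^r_\omega[D_\bullet(B_{r/2})^s]$. This extends to complex $\omega$ by analytic continuation. Hence
\[
\Delta_r(\omega)=\E^r_\omega\big[D_\bullet(B_r)^s-D_\bullet(B_{r/2})^s\big].
\]
Now apply Lemma~\ref{lem:gauss}(ii), Lemma~\ref{lem:stable} and Lemma~\ref{lem:tail}.
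\end{proof}

Introduce a second set of variables $\bar p_k$ of weight $k$, with $\bar p_0=\sigma$. For a polynomial $P(p,\bar p)$, replace $p_k$ and $\bar p_k$ by differentiation in the directions $(z^k,0)$ and $(\bar z^k,0)$. Apply the resulting operator to $\cZ_R$ at $\omega=0$, and call the result $\langle P\rangle_R$. The convention $p_0=\bar p_0=\sigma$ is consistent with this, since differentiation in the direction $(1,0)$ multiplies $\cZ_R$ by $\sigma$.

We have $\|(z^k,0)\|_r=(3r)^k$. So Lemma~\ref{lem:incr} and Cauchy's estimates give $|\langle P\rangle_r-\langle P\rangle_{r/2}|\le C_P\,r^{|P|-\kappa}$. For $|P|\le n_*$, the limit $\langle P\rangle=\lim_{R\to\infty}\langle P\rangle_R$ therefore exists, and
\begin{equation}\label{eq:rate}
|\langle P\rangle_R-\langle P\rangle|\le C_P\,R^{|P|-\kappa}.
\end{equation}
By \eqref{eq:bad}, \eqref{eq:Zreal} and Lemma~\ref{lem:geodesic}(ii) applied to $\Re z^n$ and $\Im z^n$,
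\begin{equation}\label{eq:ident}
\langle1\rangle=\E D^s,\qquad\langle p_n\rangle=\sigma\,\E[D^s\mu(z^n)]\quad\text{for }n\le n_* .
\end{equation}

\subsection{The Ward identities for the distance}\label{subsec:ward}

\begin{proposition}\label{prop:ward}
Let $P$ be a polynomial in $(p,\bar p)$, and let $\cL_n$ act on the variables $p$ only. If $n+|P|\le n_*$, then $\langle\cL_nP\rangle=0$. Consequently,
\begin{equation}\label{eq:product}
\langle P_1(p)P_2(\bar p)\rangle=(\E D^s)\,\Lambda(P_1)\Lambda(P_2)\quad\text{whenever }|P_1|+|P_2|\le n_* .
\end{equation}
\end{proposition}
\begin{proof}
We may take $P$ to be a monomial. Use the notation of \eqref{eq:mK}, with $f=\sum_{k=1}^{n_*}(t_kz^k+\bar t_k\bar z^k)$. Restrict the parameters to
\begin{equation}\label{eq:poly}
|t|\le cR^{-n},\qquad|t_k|\le cR^{-k},
\end{equation}
where $c>0$ is small and independent of $R$. On $B_{3R}$ we then have $|tV|\le Cc$, $|\phi_t(z)-z|\le CcR$ and $|f|\le Cc$. So for small $c$, the map $\phi_t$ is injective on $B_{3R}$ and maps it into $B_{4R}$. By Rouch\'e's theorem, $\phi_t(B_R)\supset\overline{B_{R/2}}$. Also $\|(m_t,K_t)\|_R\le Cc<\delta$. Define
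\[
A=\cZ_R(m_t,K_t)-\cZ_R(f,0).
\]

\emph{Step 1: $A$ is small.} By Lemma~\ref{lem:gauss}(i) and (F3),
\[
A=\E\big[D_{\Phi^R+f}(\phi_t(B_R))^s-D_{\Phi^R+f}(B_R)^s\big].
\]
Both domains contain $\overline{B_{R/2}}$. So Lemmas~\ref{lem:stable} and~\ref{lem:tail} give $|A|\le CR^{-\kappa}$.

\emph{Step 2: the derivatives of $A$ are small.} Treat $\bar t$ and $\bar t_k$ as independent complex variables that also satisfy \eqref{eq:poly}. In \eqref{eq:mK}, read $\log|1+tV|$ as $\frac12\log(1+tV)+\frac12\log(1+\bar t\,\bar V)$, and read $\log|\phi_t'|$ in the same way. Read $f\circ\phi_t$ as $\sum_k\big(t_k(z+tv)^k+\bar t_k(\bar z+\bar t\bar v)^k\big)$. Then $(m_t,K_t)$ is a complex perturbation of norm at most $Cc$, and it depends holomorphically on the parameters. By Lemma~\ref{lem:incr}, $A$ extends to a holomorphic function bounded by $C$.

Apply Lemma~\ref{lem:interp}, after rescaling, with the real and imaginary parts of $R^nt$ and $R^kt_k$ as the real coordinates. Write $\partial,\bar\partial$ for the derivatives in the $t_k$ and $\bar t_k$. For every $\epsilon>0$ we obtain
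\begin{equation}\label{eq:small}
\Big|P(\partial,\bar\partial)\frac{\partial A}{\partial t}(0)\Big|\le C_\epsilon R^{\,n+|P|-\kappa+\epsilon}.
\end{equation}
Since $n+|P|\le n_*<\kappa$, this tends to $0$ for small $\epsilon$.

\emph{Step 3: identifying the derivative.} At $t=\bar t=0$, the function $2\,\partial A/\partial t$ is the derivative of $\cZ_R$ at $(f,0)$ in the direction $(\dot m,\dot K)$ of \eqref{eq:dots}. By Lemma~\ref{lem:gauss}(iii), each monomial $z^iw^j$ of the symmetric kernel $\dot K$ contributes half the second derivative in the directions $(z^i,0)$ and $(z^j,0)$. Together with \eqref{eq:leibniz}, this gives
\[
2\,P(\partial,\bar\partial)\frac{\partial A}{\partial t}(0)=\langle\cL_nP\rangle_R .
\]
Letting $R\to\infty$ and using \eqref{eq:small} proves $\langle\cL_nP\rangle=0$.

To prove \eqref{eq:product}, fix a monomial $P_2$. Lemma~\ref{lem:unique} applies to $P_1\mapsto\langle P_1(p)P_2(\bar p)\rangle$ with $k=n_*-|P_2|$. So this functional equals $\Lambda(P_1)\langle P_2(\bar p)\rangle$. Since $\cZ_R$ is real on real perturbations, $\langle P_2(\bar p)\rangle$ is the complex conjugate of $\langle P_2(p)\rangle=\langle1\rangle\Lambda(P_2)$, which is real.
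\end{proof}

\subsection{Bounding the remainder}\label{subsec:rem}

For a perturbation $\omega=(m,K)$, expand $m$ in the monomials $z^k,\bar z^k$. Let $\hat m$ be the formal series obtained by replacing these monomials with $p_k,\bar p_k$. Define $\hat K$ by making the same replacement in each of the two variables of $K$. For example, $z^2\bar w$ becomes $p_2\bar p_1$, and $z^2=z^2w^0$ becomes $\sigma p_2$. We write $\{\cdot\}_j$ for the part of weight $j$ of a formal series.

\begin{proposition}\label{prop:taylor}
There is $\delta_1\in(0,\delta)$ such that, whenever $\|\omega\|_{4R}\le\delta_1$ and $m(0)=K(0,0)=0$,
\[
\Big|\cZ_R(\omega)-\sum_{j=0}^{n_*}\big\langle\{e^{\hat m+\hat K/2}\}_j\big\rangle\Big|\le CR^{-\kappa}.
\]
\end{proposition}
\begin{proof}
Let $\omega^{(j)}$ be the part of total degree $j$ in the expansion of $\omega$, and put $\omega_\tau=\sum_{j\ge1}\tau^j\omega^{(j)}$. There are $O(j)$ monomials of degree $j$, and each has a coefficient of modulus at most $\delta_1(12R)^{-j}$. So for $r\le R$ and $|\tau|\le2R/r$, we have $\|\omega_\tau\|_r\le C\delta_1$. Choose $\delta_1$ so that this is less than $\delta$.

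By Lemma~\ref{lem:incr}, $\tau\mapsto\Delta_r(\omega_\tau)$ is holomorphic and bounded by $Cr^{-\kappa}$ on this disk. At $\tau=1$, it therefore differs from its Taylor polynomial of degree $n_*$ by at most $Cr^{-\kappa}(r/R)^{n_*+1}$. Since $n_*+1>\kappa$, these errors sum over $r\le R$ to $O(R^{-\kappa})$.

By Taylor's formula and Lemma~\ref{lem:gauss}(iii), the coefficient of $\tau^j$ in $\cZ_R(\omega_\tau)=\sum_{r\le R}\Delta_r(\omega_\tau)$ is $\langle\{e^{\hat m+\hat K/2}\}_j\rangle_R$. The polynomial inside the brackets has coefficients of order $O(R^{-j})$. So by \eqref{eq:rate}, replacing $\langle\cdot\rangle_R$ with $\langle\cdot\rangle$ costs $O(R^{-\kappa})$ for each $j\le n_*$.
\end{proof}

\subsection{Proofs of the main results}\label{subsec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
(a) The integrability is Lemma~\ref{lem:geodesic}(i). By \eqref{eq:ident}, \eqref{eq:product} and Lemma~\ref{lem:chaos},
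\[
\sigma\,\E[D^s\mu(z^n)]=\langle p_n\rangle=\sigma M_n\,\E D^s .
\]
This proves \eqref{eq:moments} for $\sigma\ne0$. The case $\sigma=0$ follows by continuity, using Lemma~\ref{lem:geodesic}(iii).

(b) Write $F=2\sum_{k\ge1}t_kz^k$, and let $R'$ be the largest power of $2$ with $12R'\le\min(\delta_1,\frac12)R$. By the Schwarz lemma, $\|(\Re F,0)\|_{4R'}\le\delta_1$. By Lemma~\ref{lem:stable}, Lemma~\ref{lem:tail}, \eqref{eq:girsanov} and \eqref{eq:Zreal},
\[
\E\,D_{\Phi+\Re F}(B_R)^s=\cZ_{R'}(\Re F,0)+O(R^{-\kappa}).
\]
Put $a_j=\Lambda(\{e^{\sum t_kp_k}\}_j)$. By Proposition~\ref{prop:taylor} and \eqref{eq:product}, the left side of \eqref{eq:factor} equals
\[
\sum_{i+j\le n_*}a_i\bar a_j+O(R^{-\kappa}).
\]
For the right side, consider
\[
\tau\mapsto\E\Big(\int e^{\gamma F(\tau x)/2}\nu(dx)\Big)^N\Big/\,\E|\nu|^N,\qquad|\tau|<R .
\]
Since $|\gamma F/2|\le1$, the integral has real part at least $e^{-1}\cos(1)\,|\nu|$ and modulus at most $e|\nu|$. So this function is holomorphic and bounded by $C$. By Lemma~\ref{lem:chaos}, its Taylor coefficients are the $a_j$, and hence $|a_j|\le CR^{-j}$. The right side of \eqref{eq:factor} thus has main term
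\[
\Big|\sum_ja_j\Big|^2=\sum_{i+j\le n_*}a_i\bar a_j+O(R^{-n_*-1}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\alpha_\pm=s=0$ in Theorem~\ref{thm:general}(a), so that $\Phi=h$ and $q=Q$. The values of $M_2$ and $M_4$ were found in Subsection~\ref{subsec:low}. We have $Q^2/2>2$ for all $\gamma\in(0,2)$, and $Q^2/2>4$ exactly when $\gamma<2\sqrt2-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
Let $\Psi(z)=h^U(z_0+uz)$ on $U_u=(U-z_0)/u$. By (F2) and (F3),
\[
D_{h^U}(z_0-u,z_0+u)^s=|u|^{\sigma Q}D_\Psi(U_u)^s .
\]
Put $K^u(z,w)=g(z_0+uz,z_0+uw)-g(z_0,z_0)$. Let $R$ be the power of $2$ with $c\le R|u|<2c$, where $c=c(U,z_0)>0$ is small enough that
\[
B_{12R}\subset U_u,\qquad\|(0,K^u)\|_{4R}\le\delta_1,\qquad\varsigma:=g(z_0,z_0)-\log(8R|u|)>0 .
\]
The field $\Psi$ is centered, with covariance $\log\frac{8R}{|z-w|}+K^u(z,w)+\varsigma$. Recall that $\Phi^R$ has mean $-\frac\sigma2\log(8R)$. So for a homogeneous functional $\cG$ of the field on $B_R$ with $\cG(\Phi^R)\in L^\theta$,
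\[
\E\,\cG(\Psi)=e^{\sigma^2\varsigma/2}(8R)^{\sigma^2/2}\,\E^R_{(0,K^u)}\cG=|u|^{-\sigma^2/2}e^{\sigma^2g(z_0,z_0)/2}\,\E^R_{(0,K^u)}\cG .
\]
By Lemma~\ref{lem:stable}, $|D_\Psi(U_u)^s-D_\Psi(B_R)^s|\le C\cE_R(\Psi)$. Apply the last display to $D_\bullet(B_R)^s$ and to $\cE_R$, and use Lemmas~\ref{lem:tail} and~\ref{lem:gauss}(ii). This gives
\[
\E\,D_\Psi(U_u)^s=|u|^{-\sigma^2/2}e^{\sigma^2g(z_0,z_0)/2}\big(\cZ_R(0,K^u)+O(|u|^\kappa)\big).
\]
Proposition~\ref{prop:taylor} and \eqref{eq:product} now yield the expansion, with
\begin{equation}\label{eq:Tj}
T_j(u)=(\Lambda\otimes\Lambda)\big(\{e^{\widehat{K^u}/2}\}_j\big),
\end{equation}
where the two copies of $\Lambda$ act on $p$ and on $\bar p$.

Clearly $T_0=1$. Since $\Lambda(p_1)=0$, we have $T_1=0$, and the terms in $p_1\bar p_1$ do not contribute to $T_2$. The remaining part of weight two is
\[
\tfrac12u^2\big(\sigma\,\partial_z^2g\;p_2+(\partial_z\partial_wg+\sigma^2(\partial_zg)^2)\,p_1^2\big)
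\]
plus its conjugate. The formula for $T_2$ follows from $\Lambda(p_2)=\sigma M_2$ and \eqref{eq:p11}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wander}]
Take $\alpha_\pm=0$ and $s\in(0,1)$ small enough that $n_*\ge2$. Let $f=\Re z$ and $D_\tau=D_{\Phi+\tau f}(B_R)$. On $\Omega_R$, use the geodesic as a competitor for $D_\tau$ and $D_{-\tau}$. Since $y\mapsto y^s$ is concave,
\[
\tfrac12\big(D_\tau^s+D_{-\tau}^s\big)\le D_0^s\,\mu(\cosh(\xi\tau f))^s .
\]
On $\Omega_R^c$, nearly optimal paths give the same bound with $\cosh(\xi\tau R)^s$ as the last factor. Take expectations and compare the terms of order $\tau^2$. By \eqref{eq:bad} and \eqref{eq:Zreal},
\[
\tfrac14\big\langle(p_1+\bar p_1)^2\big\rangle_R\le\sigma\xi\,\E[D^s\mu(f^2)]+O(R^{2-\kappa}).
\]
Let $R\to\infty$. By \eqref{eq:product} and \eqref{eq:p11},
\[
\frac{1-M_2}{2Q-\sigma}\le\xi\,\frac{\E[D^s\mu(f^2)]}{\E D^s}.
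\]
Now let $s\to0$ and use Lemma~\ref{lem:geodesic}(iii). Since $1-M_2\to4Q^2/\cc$, we obtain $\E(\Re X)^2\ge2Q/(\xi\cc)$. By Theorem~\ref{thm:main}, $\E(\Re X)^2-\E(\Im X)^2=(2Q^2+1)/\cc$. Subtracting, and using $\xi Q=(2+\gamma^2/2)/d_\gamma$, completes the proof.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AMOS} H.~Awata, Y.~Matsuo, S.~Odake and J.~Shiraishi. Collective field theory, Calogero--Sutherland model and generalized matrix models. \emph{Phys. Lett. B} 347, 1995.

\bibitem{BBG} R.~Basu, M.~Bhatia and S.~Ganguly. Environment seen from infinite geodesics in Liouville quantum gravity. arXiv:2107.12363.

\bibitem{BJ} G.~Baverez and A.~Jego. The CFT of SLE loop measures and the Kontsevich--Suhov conjecture. arXiv:2407.09080.

\bibitem{BK} M.~Bhatia and K.~Kavvadias. Uniformity of extremal behaviour along geodesics in Liouville quantum gravity. arXiv:2608.22693.

\bibitem{BG} J.~Bouttier and E.~Guitter. The three-point function of planar quadrangulations. \emph{J. Stat. Mech.}, 2008.

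\bibitem{Cai} C.~Cai. Closed response calculus and joint densities for the Liouville quantum gravity metric. arXiv:2609.27861.

\bibitem{CC} C.~Cardoso-Perell\'o and A.~Contreras-Hip. Improved bounds for the Hausdorff dimension of Liouville quantum gravity. arXiv:2612.08222.

\bibitem{CP} A.~Chavez and D.~Pickrell. Werner's measure on self-avoiding loops and welding. \emph{SIGMA} 10, 2014.

\bibitem{DKRV} F.~David, A.~Kupiainen, R.~Rhodes and V.~Vargas. Liouville quantum gravity on the Riemann sphere. \emph{Comm. Math. Phys.} 342, 2016.

\bibitem{DDDF} J.~Ding, J.~Dub\'edat, A.~Dunlap and H.~Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132, 2020.

\bibitem{DG16} J.~Ding and S.~Goswami. Liouville first passage percolation: the weight exponent is strictly less than 1 at high temperatures. arXiv preprint, May 2016.

\bibitem{DG19} J.~Ding and S.~Goswami. Upper bounds on Liouville first-passage percolation and Watabiki's prediction. \emph{Comm. Pure Appl. Math.} 72, 2019.

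\bibitem{DGw} J.~Ding and E.~Gwynne. The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. \emph{Comm. Math. Phys.} 374, 2020.

\bibitem{DZZ} J.~Ding, O.~Zeitouni and F.~Zhang. Heat kernel for Liouville Brownian motion and Liouville graph distance. \emph{Comm. Math. Phys.} 371, 2019.

\bibitem{DF} V.~S.~Dotsenko and V.~A.~Fateev. Conformal algebra and multipoint correlation functions in 2D statistical models. \emph{Nucl. Phys. B} 240, 1984.

\bibitem{DFGPS} J.~Dub\'edat, H.~Falconet, E.~Gwynne, J.~Pfeffer and X.~Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178, 2020.

\bibitem{DS} B.~Duplantier and S.~Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.} 185, 2011.

\bibitem{FG} Z.~Fan and S.~Goswami. Roughness of geodesics in Liouville quantum gravity. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 60, 2024.

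\bibitem{FLD} Y.~V.~Fyodorov and P.~Le~Doussal. Moments of the position of the maximum for GUE characteristic polynomials and for log-correlated Gaussian processes (with an appendix by A.~Borodin and V.~Gorin). \emph{J. Stat. Phys.} 164, 2016.

\bibitem{GQW} M.~Gordina, W.~Qian and Y.~Wang. Infinitesimal conformal restriction and unitarizing measures for Virasoro algebra. arXiv:2407.09426.

\bibitem{GMconf} E.~Gwynne and J.~Miller. Confluence of geodesics in Liouville quantum gravity for $\gamma\in(0,2)$. \emph{Ann. Probab.} 48, 2020.

\bibitem{GM} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.

\bibitem{GMcov} E.~Gwynne and J.~Miller. Conformal covariance of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 57, 2021.

\bibitem{GP} E.~Gwynne and J.~Pfeffer. Bounds for distances and geodesic dimension in Liouville first passage percolation. \emph{Electron. Commun. Probab.} 24, 2019.

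\bibitem{KRV1} A.~Kupiainen, R.~Rhodes and V.~Vargas. Local conformal structure of Liouville quantum gravity. \emph{Comm. Math. Phys.} 371, 2019.

\bibitem{KRV2} A.~Kupiainen, R.~Rhodes and V.~Vargas. Integrability of Liouville theory: proof of the DOZZ formula. \emph{Ann. of Math.} 191, 2020.

\bibitem{MQ} J.~Miller and W.~Qian. The geodesics in Liouville quantum gravity are not Schramm--Loewner evolutions. \emph{Probab. Theory Related Fields} 177, 2020.

\bibitem{MS} J.~Miller and S.~Sheffield. Liouville quantum gravity and the Brownian map II: geodesics and continuity of the embedding. \emph{Ann. Probab.} 49, 2021.

\bibitem{RZ} G.~Remy and T.~Zhu. The distribution of Gaussian multiplicative chaos on the unit interval. \emph{Ann. Probab.} 48, 2020.

\end{thebibliography}
\end{document}
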